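\documentclass{amsart}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\M}{\mathcal M}
\newcommand{\YM}{\mathcal{YM}}
\newcommand{\D}{\mathcal D}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\im}{im}

\begin{document}

\title[Adiabatic limits of Yang-Mills connections]{Yang-Mills theory on collapsing four-manifolds and maps into the moduli space of flat connections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Yang-Mills connections of bounded energy on a product $B\times\Sigma$ of closed surfaces, with any compact structure group, as $\Sigma$ shrinks. They subconverge to a map from $B$ into the moduli space of flat connections which is stationary up to a pressure supported on the reducible locus. This map need not be harmonic. For the non trivial $\mathbf{SO}(3)$-bundle it is harmonic, and the lost energy goes into three kinds of bubbles and into geodesic necks. We show that the necks can carry positive energy, so that the energy identity fails.
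\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The moduli space of flat connections over a closed oriented surface $\Sigma$ carries a metric induced by the $L^2$-product, which goes back to Atiyah and Bott \cite{AB}. If $\Sigma$ is made very small, Yang-Mills theory on $B\times\Sigma$ is expected to reduce to the theory of harmonic maps from $B$ into this moduli space. For a surface $B$ this is the reduction of four-dimensional gauge theory to a sigma model which is used in physics (cf. \cite{BJSV,LP}). Hong \cite{Hong} proved that non-degenerate harmonic maps are limits of Yang-Mills connections, and Janner \cite{Janner} proved a converse for $B=S^1$. We answer the converse question when $B$ is a closed oriented surface. The expectation is correct for the bundle considered by Janner and false in general, and we find an equation which holds for every compact structure group.

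Let $G$ be a compact Lie group and $P\to\Sigma$ a principal $G$-bundle. On one side we have the quotient $\M(P)=\mathcal A_0(P)/\mathcal G(P)$ of the flat connections by the gauge group. It is a union of Riemannian manifolds, its strata, and we write $g_\M$ for their metric. A connection is \emph{irreducible} if its stabiliser is finite. A smooth harmonic map $u$ from $B$ into a stratum satisfies $\dv(2u^*g_\M-|du|^2g_B)=0$, which says that its Hopf differential is holomorphic.

On the other side we have $B\times\Sigma$ with the metric $g_B\oplus\eps^2g_\Sigma$ and a $G$-bundle which restricts to $P$ on the fibres. Locally on $B$ a connection has the form $\Xi=A+\Psi_1dx^1+\Psi_2dx^2$. We put $v_i=\partial_iA-d_A\Psi_i$ and $h=\sum\langle v_i,v_j\rangle_{L^2(\Sigma)}dx^idx^j$, and we write $f\,d\vol_B$ for the curvature along $B$. The Yang-Mills functional is $\YM^\eps(\Xi)=\int_Be$, where $e=e_0+e_1+e_2$ and
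\begin{equation*}
e_0=\eps^{-2}\|F_A\|_{L^2(\Sigma)}^2,\qquad e_1=\tr h,\qquad e_2=\eps^2\|f\|^2_{L^2(\Sigma)}.
\end{equation*}
An \emph{adiabatic sequence} is a sequence of smooth critical points $\Xi_\nu$ of $\YM^{\eps_\nu}$ with $\eps_\nu\to0$ and bounded energy; the bundles over $B\times\Sigma$ may vary. A sequence of sets $Z_\nu\subset B$ is \emph{negligible} if $Z_\nu$ is a finite union of discs and the sum of their radii tends to zero.

\begin{theorem}\label{thm:main}
Every adiabatic sequence has a subsequence for which there are a map $u:B\to\M(P)$, a function $0\le\kappa\in L^1(B)$ and negligible sets $Z_\nu$ such that the following holds.
\begin{enumerate}
\item $[A_\nu(x)]\to u(x)$ for almost every $x$, and $u$ is approximately differentiable almost everywhere on the preimage of each stratum.
\item $\int_{B\setminus Z_\nu}(|h_\nu-u^*g_\M|+e_0)\to0$, and the restriction of $e_2$ to $B\setminus Z_\nu$ converges to $\kappa$ weakly as a measure.
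\item $\kappa=0$ almost everywhere on the set where $u$ is irreducible, and in the sense of distributions
\begin{equation}\label{eq:limit}
\dv\left(2u^*g_\M-|du|^2g_B\right)+d\kappa=0 .
\end{equation}
\end{enumerate}
\end{theorem}

The function $\kappa$ is the pressure of a magnetic flux of order $1/\eps$ through $B$. Suppose for instance that $u$ is constant on a smooth domain, and that it is irreducible outside and smooth up to the boundary. Then \eqref{eq:limit} says that $\kappa$ is constant in the domain and $|du|^2=\kappa$ on its boundary, which is the free boundary condition of Alt and Caffarelli \cite{AC}. The next theorem shows that the pressure cannot be omitted, and that the harmonic map equation can fail even in the smooth part of $\M(P)$.

\begin{theorem}\label{thm:nonharmonic}
Let $G=\mathbf{SU}(2)$ and $\Sigma=\mathbb R^2/\mathbb Z^2$, so that $\M(P)$ is a flat sphere with four cone points.
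\begin{enumerate}
\item For every $(B,g_B)$ there is an adiabatic sequence whose limit $u$ takes two different cone points as values on sets of positive measure. The Hopf differential of $u$ is not holomorphic and $\kappa$ is not constant.
\item For $B=\mathbb R^2/\mathbb Z^2$ there is an adiabatic sequence whose limit is continuous, but not harmonic on the open set where it avoids the cone points.
\end{enumerate}
\end{theorem}

We call $P$ \emph{regular} if the identity component $\mathcal G_0(P)$ acts freely on $\mathcal A_0(P)$ with compact quotient $\M^g(P)$. The non trivial $\mathbf{SO}(3)$-bundle is regular (cf. \cite{DS1}). Since the transition functions over $B$ need not lie in $\mathcal G_0(P)$, a map from $B$ to $\M^g(P)$ is understood as a section of a flat bundle with finite monodromy.

\begin{theorem}\label{thm:regular}
If $P$ is regular, every adiabatic sequence has a subsequence with the following properties.
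\begin{enumerate}
\item There are a finite set $S$ and a smooth harmonic map $u:B\to\M^g(P)$ such that $[A_\nu]\to u$, $h_\nu\to u^*g_\M$ and $e_0+e_2=O(\eps_\nu^2)$, uniformly on compact subsets of $B\setminus S$.
\item There are finitely many bubbles, which are harmonic spheres in $\M^g(P)$ or Yang-Mills connections on $\mathbb C\times\Sigma$ or on $S^4$, and finitely many annuli $\{a_\nu\le|z|\le b_\nu\}$ in conformal coordinates, the necks, such that
\begin{equation}\label{eq:identity}
\lim\YM^{\eps_\nu}(\Xi_\nu)=\int_B|du|^2+\sum_{\mathrm{bubbles}}\mathrm{energy}+\sum_{\mathrm{necks}}\lim p_\nu T_\nu .
\end{equation}
Here $T_\nu=\log(b_\nu/a_\nu)$ and $p_\nu=\int_{|z|\le b_\nu}(e_2-e_0)\dv(|z|\partial_{|z|})$.
\item Each neck converges to a geodesic of length $\lim T_\nu\sqrt{|p_\nu|/2\pi}\in[0,\infty]$.
\end{enumerate}
\end{theorem}

Instantons satisfy $e_2=e_0$, so for them the last sum vanishes. In general it does not. Let $E_1$ be the energy of the instanton of charge one on $S^4$.

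\begin{theorem}\label{thm:failure}
Let $P$ be the non trivial $\mathbf{SO}(3)$-bundle over a surface of genus at least two with any metric, and let $B$ be the round sphere. For every sufficiently small $\delta>0$ there is an adiabatic sequence on a fixed bundle with $\YM^{\eps_\nu}(\Xi_\nu)=E_1+\delta$, whose limit is constant and whose bubbles are two anti-self-dual connections on $\mathbb C\times\Sigma$ of total energy $E_1$. The energy $\delta$ is carried by the necks.
\end{theorem}

\textbf{Earlier results.} The theorem of Janner concerns a three-manifold, where nothing bubbles off. In dimension four the convergence theorems known to us concern the first order instanton equation (cf. \cite{DS,Chen,Nishinou,DJZ}). Its solutions have no pressure and their limits are holomorphic. The three kinds of bubbles were found in that setting by Dostoglou and Salamon \cite{DS}, and theorem \ref{thm:epsreg} below is a second order version of their a priori estimates. Geodesic necks are known for harmonic maps and for Yang-Mills-Higgs fields on degenerating surfaces \cite{Parker,Zhu,Song}, and Li and Wang \cite{LW} disproved the energy identity for the Sacks-Uhlenbeck approximation. In theorem \ref{thm:failure} the base is fixed and the target is simply connected.

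The proof of theorem \ref{thm:main} combines the quadratic local model of the moduli space \cite{AMM,Hueb} with the idea of concentration-cancellation of DiPerna and Majda \cite{DM}, which Sandier and Serfaty \cite{SS} applied to Ginzburg-Landau vortices. The main new point is that the energy normal to each stratum disappears in the limit. Min-max among circle invariant connections goes back to \cite{SSU}.

\textbf{Outline.} Sections \ref{sec:pre} and \ref{sec:moduli} contain the basic identities and the charts of the moduli space, and section \ref{sec:apriori} contains the a priori estimates. The four theorems are then proved, in the order above, in sections \ref{sec:main} to \ref{sec:failure}. The appendix contains two lemmas about negligible sets.

\begin{remark}
We do not study the regularity of the solutions of \eqref{eq:limit}, and we make no claim for $\dim B\ge3$.
\end{remark}

\section{Preliminaries}\label{sec:pre}

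We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the norm and the product of $L^2(\Sigma)$, and we put $\D_A=d_A+d_A^*$ and $\|b\|_A=\|b\|+\|\D_Ab\|$. Discs $D_r(x)$ and integrals over $B$ refer to $g_B$. Constants $c$ depend only on the geometric data and on the energy bound.

By conformal invariance we may use the \emph{stretched metric} $\eps^{-2}g_B\oplus g_\Sigma$, which has uniformly bounded geometry. Norms of the curvature $F$ of $\Xi$ and of its derivatives refer to this metric, and $\hat\Delta$ is the Laplacian $\dv\mathrm{grad}$ of the stretched base. We split $F=F_0+F_1+F_2$ according to the number of differentials from $B$, so that $F_0=F_A$ and $e_j=\eps^{-2}\|F_j\|^2$. We put $F'=F_0+F_2$.

Let $\Xi$ be Yang-Mills, $g_B=\lambda^2|dx|^2$ and $\nabla_i=\partial_i+[\Psi_i,\cdot]$. Then
\begin{equation}\label{eq:ym}
\nabla_1v_1+\nabla_2v_2=\lambda^2\eps^{-2}d_A^*F_A,\qquad \|\D_AF_1\|\le c\|\nabla F'\| .
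\end{equation}
The identity is the fibre component of $d_\Xi^*F=0$, and the inequality follows from the base component and the Bianchi identity. If $V$ is a gauge equivariant vector field on $\mathcal A(P)$, then $\nabla_i(V(A))=DV(A)v_i$. Hence the $1$-form $J_V=\sum\langle V(A),v_i\rangle dx^i$ on $B$ satisfies
\begin{equation}\label{eq:current}
\dv J_V=\tr\langle DV(A)v,v\rangle+\eps^{-2}\langle d_AV(A),F_A\rangle .
\end{equation}
Integrating the Yang-Mills stress-energy tensor over the fibres we obtain
\begin{equation}\label{eq:stress}
\dv\Theta=0,\qquad\Theta:=2h-(e_0+e_1-e_2)g_B .
\end{equation}

In the Weitzenb\"ock formula for $F$, the terms with two fibre indices combine to the Hodge Laplacian $\Delta_A$ of the fibre. The curvature terms with two base indices vanish on $F'$, and the mixed terms change the number of base differentials by one. If $\nabla_B$ is the derivative along the stretched base, we get
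\begin{equation}\label{eq:massive}
(\nabla_B^*\nabla_B+\Delta_A)F'=F_1\#F_1,
\end{equation}
where $\#$ is a pointwise bilinear expression, and
\begin{equation}\label{eq:bochner}
\tfrac12\hat\Delta\|F\|^2\ge\|\nabla_BF\|^2+\|\D_AF\|^2-c\int_\Sigma|F_1|^2|F'|-c\eps^2\|F\|^2 .
\end{equation}
Finally, by the estimates of Uhlenbeck \cite{Uh},
\begin{equation}\label{eq:local}
\sup_{\{x\}\times\Sigma}|\nabla^kF|^2\le c_k\int_{D_\eps(x)}e
\end{equation}
if the right hand side is small. It is also enough that all balls of some fixed stretched radius have small energy.

\section{The moduli space $\M(P)$}\label{sec:moduli}

On $\Sigma$ we use $W^{1,2}$-connections and $W^{2,2}$-gauge transformations. The quotient is a metric space which contains $\M(P)$ as a compact subset. A stratum is the set of points of $\M(P)$ whose stabiliser has a given dimension and a given number of components.

\begin{lemma}\label{lem:chart}
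Let $A_0$ be flat and $0<\delta<1$. There are a gauge invariant neighbourhood of $A_0$ and, on it, smooth invariant functions $\tau=(\tau_1,\dots,\tau_m)$ and $\varrho^2\ge0$, smooth equivariant vector fields $V_0,\dots,V_m$ and a constant $C$ such that the following holds.
\begin{enumerate}
\item $\{\varrho=0\}$ represents an open subset of the stratum of $[A_0]$. On it $\tau$ is a chart and $|d\tau|^2=(1+O(\delta))g_\M$.
\item $\langle d_AV_0,F_A\rangle\ge\|F_A\|^2$, and $\langle d_AV_j,F_A\rangle=0$ for $j\ge1$.
\item $\|V_0\|\le C\varrho$, $\|V_j\|\le C$, and the derivatives of $\tau$, $\varrho$, $V_0,\dots,V_m$ in a direction $b$ are bounded by $C\|b\|_A$.
\item For each $A$ there is an $L^2$-orthogonal projection $\Pi$ onto a space of $1$-forms, isometrically identified with $\mathbb R^m$, such that for all $b$
\begin{gather}
\|b-\Pi b\|^2\le\langle DV_0(A)b,b\rangle+\delta^2\|b\|^2+C\|\D_Ab\|^2,\label{eq:normal}\\
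|d\tau(b)-\Pi b|+|(\langle V_j,b\rangle)_{j\ge1}-\Pi b|\le\delta\|b\|_A.\label{eq:tangent}
\end{gather}
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Gamma$ be the stabiliser of $A_0$. By the slice theorem it suffices to define everything $\Gamma$-equivariantly for $A=A_0+a$ with $d_{A_0}^*a=0$. We write the harmonic part of $a$ as $\tau+n$, where $\tau$ lies in the space $\mathbb R^m$ of $\Gamma$-invariant harmonic forms and $n$ is orthogonal to this space. Let $\Pi$ be the projection onto $\mathbb R^m$, and let $\sigma$ be the component of $F_A=d_{A_0}a+\frac12[a\wedge a]$ in $\im d_{A_0}$. By the inverse function theorem $(\tau,n,\sigma)$ are coordinates on the slice.

The harmonic part of $F_A$ is determined by the numbers $\int_\Sigma\langle[\xi,a]\wedge a\rangle$ with $d_{A_0}\xi=0$. Now $[\xi,\cdot]$ preserves the Hodge decomposition and annihilates $\tau$, and the wedge pairing of two coclosed forms depends only on their harmonic parts. Hence the harmonic part of $F_A$ is a quadratic function $q(n)$, and
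\[\|F_A\|^2=\|q(n)\|^2+\|\sigma\|^2 .\]
We put $\varrho^2=\|n\|^2+\|\sigma\|^2$, $V_0=n\partial_n+\sigma\partial_\sigma$ and $V_j=\partial/\partial\tau_j$. Then (2) and (3) are clear.

Since $V_0$ vanishes on the orbit of $A_0$, the operator $DV_0(A_0)$ is the orthogonal projection onto the complement of $\mathbb R^m\oplus\im d_{A_0}$. The component of $b$ in $\im d_{A_0}$ is bounded by a multiple of $\|d_{A_0}^*b\|$. So (4) holds at $A_0$ with $\delta=0$. All terms depend continuously on $A$ as forms on $W^{1,2}$, and near $A_0$ the norm $\|\cdot\|_A$ is uniformly equivalent to the $W^{1,2}$-norm. This gives (4) on a neighbourhood.

The flat points of the slice with stabiliser $\Gamma$ are those with $n=0$ and $\sigma=0$. A tangent vector to the stratum is represented by a form $b$ with $\D_Ab=0$ and $DV_0(A)b=0$, and its length is $\|b\|$. Thus (1) follows from (4).
\end{proof}

Assume now that $P$ is regular. Then flat connections have no parallel sections. By Uhlenbeck compactness (cf. \cite[Lemma 7.6]{DS}) every $A$ with $\|F_A\|$ small satisfies
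\begin{equation}\label{eq:poincare}
\|\xi\|_{L^4}\le c\|d_A\xi\|,\quad\|\xi\|_{L^\infty}+\|d_A\xi\|\le c\|d_A^*d_A\xi\|,\quad\|b\|_{L^4}\le c\|b\|_A
\end{equation}
for $0$-forms $\xi$ and $1$-forms $b$. Moreover, $\mathcal A_0(P)$ is a submanifold with normal spaces $\im d_{A_0}^*$. So we can write $A=A_0+d_{A_0}^*\omega$ in a unique way with $A_0$ flat and $\|A-A_0\|_{W^{1,2}}\le c\|F_A\|$. The map $\pi(A)=[A_0]\in\M^g(P)$ is smooth with bounded derivatives.

At a flat connection $d\pi$ is the projection onto the harmonic forms, and
\begin{equation}\label{eq:hess}
\nabla d\pi(b,b)=0\qquad\text{for harmonic }b .
\end{equation}
To see this, differentiate $\pi(A(t))$ twice, where $A(t)$ is the horizontal lift of a geodesic with $\dot A(0)=b$. The geodesic equation says that $\ddot A$ has no harmonic part (cf. \cite[Section 4]{Janner}).

\section{A priori estimates for the Yang-Mills connections}\label{sec:apriori}

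\begin{lemma}\label{lem:cutoff}
For every adiabatic sequence there are Lipschitz functions $\zeta_\nu:B\to[0,1]$, equal to $1$ outside negligible sets, such that $|F|+|\nabla F|\to0$ uniformly over the support of $\zeta_\nu$ and
\[\int_B\left(|d\zeta_\nu|^2+\zeta_\nu^2\,\eps_\nu^{-2}\|\D_AF\|^2\right)\to0 .\]
\end{lemma}

\begin{proof}
We choose a maximal family of disjoint discs of radius $\eps$, each with energy greater than $|\log\eps|^{-1/2}$. There are at most $c|\log\eps|^{1/2}$ of them. Let $d$ be the distance from their centres. Let $\zeta=0$ for $d\le\eps^{1/2}$, let $\zeta=1$ for $d\ge\eps^{1/4}$, and let $\zeta$ be affine in $\log d$ in between. Then $\int|d\zeta|^2\le c|\log\eps|^{-1/2}$ and $\eps|d\zeta|\le\eps^{1/2}$, and the uniform convergence follows from \eqref{eq:local}. We multiply \eqref{eq:bochner} by $\zeta^2$ and integrate by parts:
\[\int_B\zeta^2\eps^{-2}\|\D_AF\|^2\le c\int_B\left(\eps^2|d\zeta|^2+\zeta^2\sup\nolimits_\Sigma|F|+\eps^2\right)e\to0.\qedhere\]
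\end{proof}

\begin{theorem}\label{thm:epsreg}
Let $P$ be regular. There are positive constants $\eta$, $r_0$, $c$ such that the following holds. Let $\Xi$ be Yang-Mills over $D_r(x)$, where $8\eps\le r\le r_0$ and $m^2:=\int_{D_r(x)}e\le\eta$, and put $R=r/\eps$. Then over $x$
\begin{equation}\label{eq:epsreg1}
|F|\le cm/R,\qquad|F'|+|\nabla F'|+|\nabla^2F'|\le cm/R^2,
\end{equation}
and the map $u=\pi(A)$ satisfies, with respect to $g_B$,
\begin{equation}\label{eq:epsreg2}
r|du|\le cm,\qquad r^2\left(|h-u^*g_\M|+|\tr\nabla du|+R(e_0+e_2)\right)\le cm^2/R .
\end{equation}
\end{theorem}

The constants do not deteriorate when $g_B$ is scaled up. In particular the theorem holds on $\mathbb C\times\Sigma$ for all $R\ge8$.

\begin{proof}
We work on the stretched disc of radius $R$. By \eqref{eq:local} the curvature is small on the disc of radius $R-1$, so \eqref{eq:poincare} gives
\[\int_\Sigma|F_1|^2|F'|\le c\|F_1\|\left(\|F_1\|+\|\D_AF_1\|\right)\|\D_AF'\| .\]
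Hence \eqref{eq:bochner} implies $\hat\Delta\|F\|^2\ge-c\|F\|^4-cR^{-2}\|F\|^2$. The mean value inequality for such functions with small integral (cf. \cite[Section 4.3]{MS}) gives $\|F\|\le cm/R$ on the disc of radius $R/2$. By \eqref{eq:local}, $|\nabla^kF|\le c_km/R$ on the disc of radius $R/2-1$. There \eqref{eq:massive} and \eqref{eq:poincare} yield
\[\hat\Delta\|F'\|^2\ge c^{-1}\|F'\|^2-cm^4R^{-4} .\]
By the maximum principle $\|F'\|^2\le cm^4R^{-4}+cm^2e^{-R/c}\le cm^2R^{-4}$ on the disc of radius $R/4$. Interior estimates for \eqref{eq:massive} now give \eqref{eq:epsreg1}.

By \eqref{eq:ym} and the chain rule, in the stretched metric
\[\tr\nabla du=\tr\nabla d\pi(A)(v,v)+d\pi(A)d_A^*F_A .\]
By \eqref{eq:epsreg1} and \eqref{eq:ym}, up to errors $O(m/R^2)$ in $W^{1,2}$ the connection $A$ equals a flat connection $A_0$ and the components of $F_1$ equal $A_0$-harmonic forms of size $O(m/R)$. So $h-u^*g_\M$ is $O(m^2/R^3)$, and by \eqref{eq:hess} so is the first term on the right. The second term is $O(m^2/R^4)$ because $d\pi(A_0)d_{A_0}^*=0$. Scaling back we obtain \eqref{eq:epsreg2}.
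\end{proof}

\section{Proof of the main theorem}\label{sec:main}

We prove theorem \ref{thm:main} in six steps, passing to subsequences when necessary and often omitting the index $\nu$. Let $\zeta$ be as in lemma \ref{lem:cutoff} and $\hat e=e+\eps^{-2}\|\D_AF\|^2$, so that $\int\zeta^2\hat e$ is bounded. By Uhlenbeck compactness $[A_\nu(x)]$ approaches $\M(P)$ uniformly on the support of $\zeta_\nu$.

\medskip
\textbf{Step 1.} \emph{Assertion (1) holds.}

We call a bounded smooth invariant function $\varphi$ on $\mathcal A(P)$ admissible if $|d\varphi(A)b|\le C\|b\|_A$ for some $C$. Smooth functions of $(\tau,\varrho^2)$ with small support are admissible, so countably many admissible functions separate the points of $\M(P)$. For each admissible $\varphi$ the sequence $\zeta\varphi(A_\nu)$ is bounded in $W^{1,2}(B)$. By the theorem of Rellich $[A_\nu]$ converges almost everywhere to a map $u$, and $\varphi\circ u\in W^{1,2}(B)$ for every admissible $\varphi$. Taking $\varphi=\tau_j$ near a given point and using lemma \ref{lem:chart}(1) we obtain the approximate differentiability.

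\medskip
\textbf{Step 2.} \emph{There are negligible sets $Z_\nu$, with $\zeta_\nu=1$ outside $Z_\nu$, such that}
\begin{equation}\label{eq:maximal}
\int_{Z'_\nu\setminus Z_\nu}e\to0\qquad\text{\emph{for every negligible sequence }}Z_\nu' .
\end{equation}

By a diagonal argument the supremum of $\limsup\int_{Z_\nu}e$ over all negligible sequences is attained, as a limit along a subsequence. The claim follows because the union of two negligible sequences is negligible.

\medskip
We now fix $\delta>0$. The push-forward of the measure $\zeta^2e$ under $[A_\nu]$ converges weakly to a measure $\mu$ on $\M(P)$. Countably many of the sets $\{\varrho=0\}$ of lemma \ref{lem:chart} cover $\M(P)$. So there are finitely many disjoint compact sets $K_l$, each contained in one of them, whose union has a complement of measure at most $\delta$ both for $\mu$ and for $u_*\vol_B$.

In the chart of $K_l$ we choose an admissible function $\chi_l=\chi'(\tau)\chi''(\varrho)$ with values in $[0,1]$ and equal to $1$ on $K_l$. We first fix $\chi'$ with support close to $\tau(K_l)$. Then we take for $\chi''$ a logarithmic cutoff, with support close to $0$ and with $\varrho\,|d\chi''/d\varrho|$ small. In this way the $\chi_l$ have disjoint supports and
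\begin{equation}\label{eq:chi}
\|V_0\|\,|d\chi_l(b)|\le\delta^2\|b\|_A,\qquad\limsup\int_B\zeta^2\Big(1-\sum\chi_l(A)^2\Big)e\le\delta .
\end{equation}
Below, $c$ does not depend on $\delta$, and $o(1)$ refers to $\nu\to\infty$ with $\delta$ fixed.

\medskip
\textbf{Step 3.} \emph{The forms $\alpha_{lj}=\zeta^2\chi_l(A)\,d(\tau_j(A))$ on $B$ satisfy}
\begin{equation}\label{eq:step3}
\int_{B\setminus Z_\nu}\Big(\Big|h-\sum_{l,j}\alpha_{lj}\otimes\alpha_{lj}\Big|+e_0\Big)\le c\delta+o(1).
\end{equation}

We apply \eqref{eq:current} to $V=\sum\chi_l^2V_0$, multiply by $\zeta^2$ and integrate. The left hand side tends to zero because $\|d\zeta\|_{L^2}\to0$. By \eqref{eq:chi} and lemma \ref{lem:chart}(2),
\[\sum_l\int_B\zeta^2\chi_l^2\left(\tr\langle DV_0v,v\rangle+e_0\right)\le c\delta^2\int_B\zeta^2\hat e+o(1).\]
By \eqref{eq:normal} and lemma \ref{lem:cutoff} it follows that
\[\sum_l\int_B\zeta^2\chi_l^2\left(\|v-\Pi v\|^2+e_0\right)\le c\delta^2+o(1).\]
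Thus we may replace $v$ by $\Pi v$ in $\chi_l^2h$, and then by $d\tau(v)$ using \eqref{eq:tangent}. The part $(1-\sum\chi_l^2)(|h|+e_0)$ is controlled by \eqref{eq:chi}.

\medskip
\textbf{Step 4.} $\int_{B\setminus Z_\nu}(|h-u^*g_\M|+e_0)\to0$.

Let $\alpha'_{lj}=\zeta^2J_{\chi_lV_j}$. By \eqref{eq:current} and lemma \ref{lem:chart}(2),(3), both $|d\alpha_{lj}|$ and $|d^*\alpha'_{lj}|$ are at most $C_\delta(\zeta^2\hat e+|d\zeta|^2)$, so they are bounded in $L^1$. By \eqref{eq:tangent}, $\sum\|\alpha_{lj}-\alpha'_{lj}\|_{L^2}^2\le c\delta^2$. Let $\alpha''_{lj}$ be the sum of $\alpha_{lj}$ and the exact part of $\alpha'_{lj}-\alpha_{lj}$. Then
\[d\alpha''_{lj}=d\alpha_{lj},\qquad d^*\alpha''_{lj}=d^*\alpha'_{lj},\qquad\sum\|\alpha''_{lj}-\alpha_{lj}\|_{L^2}^2\le c\delta^2 .\]
By lemma \ref{lem:forms}, $\alpha_{lj}''$ converges in $L^2$ to its weak limit outside negligible sets.

Let $\varphi_{lj}$ be an admissible function equal to $\tau_j$ near the support of $\chi_l$. By step 1, $\alpha_{lj}$ converges weakly to $\bar\alpha_{lj}=\chi_l(u)\,d(\varphi_{lj}\circ u)$, and the last inequality passes to the weak limits. Put $h^\delta=\sum\bar\alpha_{lj}\otimes\bar\alpha_{lj}$. By \eqref{eq:step3} and \eqref{eq:maximal},
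\[\limsup\int_{B\setminus Z_\nu}\left(|h-h^\delta|+e_0\right)\le c\delta .\]
Along a diagonal subsequence this holds for a sequence $\delta\to0$. Hence $h^\delta$ is a Cauchy sequence in $L^1$. By lemma \ref{lem:chart}(1), $h^\delta=(1+O(\delta))u^*g_\M$ almost everywhere on $u^{-1}(\bigcup K_l)$, and the complement of this set has area at most $\delta$. So $h^\delta\to u^*g_\M$ in $L^1$.

\medskip
\textbf{Step 5.} \emph{Assertion (2) and equation \eqref{eq:limit} hold.}

Let the measure $\kappa$ be the weak limit of $e_2$ restricted to $B\setminus Z_\nu$. By \eqref{eq:stress}, lemma \ref{lem:growth} and \eqref{eq:maximal} we have $\int_{B\setminus Z_\nu}\langle\Theta,\nabla\xi\rangle\to0$ for every vector field $\xi$. By step 4 this is \eqref{eq:limit}. De Philippis and Rindler \cite{DPR} proved that, if the divergence of a square matrix valued measure is a measure, then the singular part takes values in the non-invertible matrices. The singular part of $2u^*g_\M-|du|^2g_B+\kappa g_B$ is a multiple of $g_B$, so it vanishes and $\kappa\in L^1$.

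\medskip
\textbf{Step 6.} \emph{$\kappa$ vanishes where $u$ is irreducible.}

Near an irreducible flat connection $\|\xi\|\le C\|d_A\xi\|$ for all $0$-forms. Let $\varphi$ be admissible with support in such a neighbourhood. The functions $f_\nu=(\zeta\varphi(A_\nu))^2$ are bounded in $W^{1,2}\cap L^\infty$ and converge in $L^2$ to $f=(\varphi\circ u)^2$. By lemma \ref{lem:cutoff}, $\int f_\nu e_2\to0$.

Let $f_\nu^s(x)$ be the mean of $f_\nu$ over $D_s(x)$; then $f_\nu^s\to f^s$ uniformly. Outside the set $Y_\nu^L=Y^L(|df_\nu|^2)$ of the appendix, the Poincar\'e inequality on dyadic discs gives $|f_\nu-f^s_\nu|\le c\sqrt{Ls}$. Therefore
\[\int_Bf^s\kappa\le c\sqrt{Ls}+\sup\varphi^2\cdot\limsup_\nu\int_{Y^L_\nu\setminus Z_\nu}e .\]
The last term tends to zero as $L\to\infty$, since otherwise a diagonal sequence would contradict \eqref{eq:maximal}. Letting $s\to0$ and then $L\to\infty$ we get $\int f\kappa=0$. Countably many such $\varphi$ suffice, and theorem \ref{thm:main} is proved.\qed

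\section{Limits which are not harmonic}\label{sec:nonharmonic}

We identify $\mathbf{SU}(2)$ with the unit quaternions and denote the first coordinate of $\Sigma=\mathbb R^2/\mathbb Z^2$ by $y$. A connection is \emph{symmetric} if it is pulled back from $B\times\mathbb R/\mathbb Z$ and is invariant under a lift $R$ of $y\mapsto-y$ with $R^2=-1$. Its restrictions to the fibres are flat. Let $U(x)$ be its holonomy around the $y$-circle, and define $\phi:B\to[0,\pi]$ by $\cos\phi=\mathrm{Re}\,U$. Then $|d\phi|^2\le e_1$. For an adiabatic sequence of symmetric connections, $\phi_\nu$ converges weakly in $W^{1,2}$ to a function $\phi$. The limit map is $u=[\phi\,\mathbf i\,dy]$, with $u^*g_\M=d\phi\otimes d\phi$, and $u(x)$ is a cone point exactly if $\phi(x)\in\{0,\pi\}$.

Over $y=0$ and $y=\frac12$ the lift $R$ acts by parallel unit sections $\sigma_0$, $\sigma_1$ of the adjoint bundle. The curvature along $B$ is there $f_j\sigma_j\,d\vol_B$, and $n_j=\frac1{2\pi}\int_Bf_j$ is the degree of an eigenbundle of $\sigma_j$. The invariance shows that the parallel transport of $\sigma_1$ to $y=0$ is $\hat\sigma_1=U^{-1}\sigma_0$. Hence $\phi$ is the angle between $\sigma_0$ and $\hat\sigma_1$.

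\begin{lemma}\label{lem:symmetric}
Let $n\in\mathbb N$ and let $\phi_0:B\to[0,\pi]$ be smooth, with $\phi_0=0$ on one disc of small radius $r$ and $\phi_0=\pi$ on another. Then there is a symmetric Yang-Mills connection with $n_0=2n$, $n_1=0$ and $\YM^\eps\le\int_B|d\phi_0|^2+c\eps^2n^2/r^2$.
\end{lemma}

\begin{proof}
We start with the connection $\phi_0\,\mathbf i\,dy$ and $R=\mathbf k$. Over each of the two discs $\sigma_0$ extends to a parallel $R$-invariant section $\sigma$. At $y=\frac12$ we have $\sigma=\sigma_1$ over the first disc and $\sigma=-\sigma_1$ over the second. Over both discs we add $a\sigma$, where $a$ is a real $1$-form which vanishes near the boundary and equals $-n\,d\theta$ near the centre. We remove the singularity with the gauge transformation $e^{n\theta\sigma}$. The new connection is symmetric and has the stated degrees and energy bound.

By R\aa de \cite{Rade} the Yang-Mills flow on the three-manifold $B\times\mathbb R/\mathbb Z$ is unique, exists for all times and converges in $W^{1,2}$ to a Yang-Mills connection. The limit is $R$-invariant, and it is smooth after a continuous gauge transformation, which does not change the degrees.
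\end{proof}

A symmetric connection is invariant along the second circle of $\Sigma$. So a ball of stretched radius $\rho$ has energy at most $c\rho$, and \eqref{eq:local} holds at every point.

\begin{proof}[Proof of theorem \ref{thm:nonharmonic}(1)]
We fix $\phi_0$ and $r$ and take $n=\lfloor1/\eps\rfloor$ in the lemma. By \eqref{eq:local} the functions $\eps f_j$ are bounded in $L^2(B)$. Their weak limits $\bar f_j$ satisfy $\int\bar f_0=4\pi$ and $\int\bar f_1=0$. By lemma \ref{lem:cutoff}, $\zeta\eps(f_0\sigma_0-f_1\hat\sigma_1)\to0$ in $L^2$. Therefore $\bar f_0=\bar f_1\cos\phi$ and $\bar f_1\sin\phi=0$, and so
\[\int_{\{\phi=0\}}\bar f_1=2\pi,\qquad\int_{\{\phi=\pi\}}\bar f_1=-2\pi .\]
Both sets have positive measure. The Hopf differential $(\partial\phi)^2$ vanishes almost everywhere on them, but not identically. Hence it is not holomorphic, and $d\kappa\neq0$ by \eqref{eq:limit}.
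\end{proof}

\begin{proof}[Proof of theorem \ref{thm:nonharmonic}(2)]
Let $M$ be a large constant and $k=\lfloor M|\log\eps|\rfloor$. We apply the lemma on the torus $\mathbb R/\mathbb Z\times\mathbb R/k^{-1}\mathbb Z$ with $n=1$ and $r=\eps^{1/2}$, and we pull the result back to $B$. To define $\phi_0$ we start with the piecewise affine function of $x^1$ which equals $s$ at $0$ and $\pi-s$ at $\frac12$. We deform it to $0$ near $(0,0)$ and to $\pi$ near $(\frac12,0)$ by logarithmic cutoffs between the radii $2\eps^{1/2}$ and $\eps^{1/4}$, and we smooth it. The energy on $B$ is at most $4(\pi-2s)^2+cMs^2+o(1)$. We fix $s=s(M)$ so small that $4(\pi-2s)^2+cMs^2<4\pi^2$.

The limit $\phi$ depends only on $x^1$ and is the uniform limit of the means of $\phi_\nu$ over $x^2$. Since $\int_0^1|\phi'|^2<4\pi^2$, its oscillation is less than $\pi$.

Next, $\phi_\nu$ attains both $0$ and $\pi$, because otherwise $\hat\sigma_1$ would be homotopic to $\pm\sigma_0$ and $n_1=\pm n_0$. Each period strip has energy at most $4\pi^2/k$, so $|d\phi_\nu|\le c\eps^{-1}k^{-1/2}$ by \eqref{eq:local}. We use this bound up to the radius $\eps$ and the Cauchy-Schwarz inequality between the radii $\eps$ and $1/k$. It follows that $\phi_\nu(x)$ differs from the mean over $D_{1/k}(x)$ by at most $c(|\log\eps|/k)^{1/2}$, with $c$ independent of $M$. This mean differs from the mean over $x^2$ by $O(k^{-1/2})$. Hence the oscillation of $\phi$ is at least $\pi-cM^{-1/2}>0$.

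So $\phi$ is not constant, and its maximum or its minimum lies in $(0,\pi)$. By the maximum principle it is not harmonic on $\{0<\phi<\pi\}$.
\end{proof}

\section{Bubbles and necks}\label{sec:necks}

In this section $P$ is regular, and we embed $\M^g(P)$ isometrically in a Euclidean space. Let $z=e^{t+i\theta}$ be a conformal coordinate on $B$, translated by an amount which may depend on $\nu$. Let $m(t)^2$ be the energy over $[t-1,t+1]\times S^1$. A \emph{neck} is a sequence of annuli $N=\{a\le|z|\le b\}$ such that $\eps\ll a\ll b\ll1$ and the supremum $m_*$ of $m(t)$ over $[\log a,\log b]$ tends to zero. We define $T$ and $p$ as in theorem \ref{thm:regular}, and we put $q=\sqrt{|p|/2\pi}$ and $u=\pi(A)$.

\begin{theorem}\label{thm:neck}
The energy of a neck is $pT+o(1)$, and the contribution of $e_0$, $e_2$ and $v_\theta$ to it tends to zero. If $qT\to0$, the diameter of $u(N)$ tends to zero. If $qT\to\ell\in(0,\infty]$, a subsequence of the maps $u(\log\sqrt{ab}+s/q,\theta)$ converges locally uniformly for $|s|<\ell/2$ to a geodesic with unit speed.
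\end{theorem}

\begin{proof}
All densities and derivatives refer here to $dt^2+d\theta^2$. Let $d(t)$ be the distance from $t$ to the ends of $[\log a,\log b]$, so that $e^t/\eps\ge e^{d}$. By \eqref{eq:epsreg2},
\[|du|\le cm,\qquad|\Delta u|\le cm^2,\qquad|h-u^*g_\M|+|\tr\nabla du|+e_0+e_2\le cm_*^2e^{-d}.\]
We apply \eqref{eq:stress} to the conformal vector field $\partial_t$:
\begin{equation}\label{eq:pohozaev}
H(t):=\int_{S^1}\left(\|v_t\|^2-\|v_\theta\|^2+e_2-e_0\right)d\theta=\int_{|z|\le e^t}(e_2-e_0)\dv_{g_B}\partial_t .
\end{equation}
Thus $p=H(\log b)$ and $q\le cm_*$. Since $e_0+e_2\le cm_*^2\eps^2e^{-2t}$ on $N$, we obtain
\begin{equation}\label{eq:poh2}
\int_{S^1}\left(|u_t|^2-|u_\theta|^2\right)d\theta=p+O(m_*^2e^{-d}).
\end{equation}

Let $\bar u(t)$ be the mean of $u$ over $\theta$ and $w=u-\bar u$. The Green function $\mathsf G$ of $\mathbb R\times S^1$ for functions with vanishing means satisfies $\int e^{|t|/2}|d\mathsf G|<\infty$. We cut off $w$ near the ends and obtain the following implication for any weight $\omega(t)$ with $|(\log\omega)'|\le\frac12$:
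\begin{equation}\label{eq:green}
|\Delta u|\le\omega\quad\Longrightarrow\quad|dw|\le c(\omega+m_*e^{-d/2}).
\end{equation}
Put $\omega_0=q+m_*e^{-d/2}$ and $M=\sup m/\omega_0$. Then $|\Delta u|\le cm_*M\omega_0$, and so $|dw|\le c(m_*M+1)\omega_0$. Since $u_\theta=w_\theta$, \eqref{eq:poh2} gives $M\le c(m_*M+1)$, and hence $M\le c$. Now $|\Delta u|\le c\omega_0^2$, and a second use of \eqref{eq:green} gives $|dw|\le c(q^2+m_*e^{-d/2})$.

By \eqref{eq:poh2} both $\int_{S^1}e\,d\theta$ and $2\pi|\bar u'|^2$ are therefore equal to $p+O(q^4+m_*^2e^{-d})$. Since $q\to0$ and the energy is bounded, $q^2T$ is bounded and $q^4T\to0$. This proves the first two assertions.

If $qT\to\ell>0$ and $s$ stays in a compact subset of $(-\ell/2,\ell/2)$, then $d$ is at least a fixed multiple of $T$, so $e^{-d/2}=o(q^2)$. Hence $|\bar u'|=(1+o(1))q$ and $\bar u''=\mathrm{II}(\bar u',\bar u')+o(q^2)$, where $\mathrm{II}$ is a smooth extension of the second fundamental form. The last assertion follows from the Arzel\`a-Ascoli theorem.
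\end{proof}

\begin{proof}[Proof of theorem \ref{thm:regular}]
We decrease $\eta$ so that harmonic spheres of energy at most $\eta$ are constant. Let $S$ be the set of atoms of mass at least $\eta$ of the weak limit of $e$. By theorem \ref{thm:epsreg} the maps $\pi(A_\nu)$ converge in $C^1_{\mathrm{loc}}(B\setminus S)$ to a harmonic map of finite energy, which extends over $S$ by \cite{SU}. This proves (1).

For (2) we use the usual induction (cf. \cite{Parker}). An atom of mass $m\ge\eta$ gives radii $\eps\ll b\ll1$ such that the discs of radius $4b$ around it, and also concentric discs of radius $o(b)$, have energy $m+o(1)$. Let $r\ge\eps$ be the least radius such that some disc of radius $r$ inside the large disc has energy at least $m-\eta/2$. Then $r=o(b)$. We move the origin, by $o(b)$, to the centre of such a disc and rescale $B$ by $1/r$.

If $r/\eps$ is bounded, Uhlenbeck compactness gives a Yang-Mills connection on $\mathbb C\times\Sigma$ and finitely many on $S^4$. No other energy is lost on compact sets, by the energy identity of Rivi\`ere \cite{Riv}. If $r/\eps\to\infty$, the proof of (1) gives a harmonic sphere and finitely many atoms. By the minimality of $r$ each of them has mass at most $m-\eta/2$, so the induction applies to them and terminates.

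In both cases we choose $r\ll a\ll b$ such that the energy of $\{|z|\le a\}$ tends to the total mass of the rescaled limit. At any scale between $a$ and $b$ the energy outside $\{|z|\le r\}$ is at most $\eta/2+o(1)$. By theorem \ref{thm:epsreg} the rescaled sequence converges on $\mathbb C\setminus\{0\}$, together with its energy density, to a harmonic map. This map is constant, so $\{a\le|z|\le b\}$ is a neck. Now (2) and (3) follow from theorem \ref{thm:neck}.
\end{proof}

\section{Failure of the energy identity}\label{sec:failure}

Let $P$ be as in theorem \ref{thm:failure} and $X=S^2\times\Sigma$. The circle acts on $S^2=\mathbb C\cup\{\infty\}$ by rotations, and it fixes the two \emph{polar fibres} over $0$ and $\infty$.

\begin{lemma}\label{lem:bundle}
There is an $S^1$-equivariant $\mathbf{SO}(3)$-bundle $Q\to X$ with $p_1=-4$ which restricts to $P$ on the fibres, such that $S^1$ acts with weight one over the polar fibres. For small $\eps$ it carries an invariant anti-self-dual connection.
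\end{lemma}

\begin{proof}
Let $0\to L_0\to V\to L_1\to0$ be a non-split extension of line bundles on $\Sigma$ with $\deg L_j=j$. Then every line subbundle of $V$ has degree at most $0$. We pull $V$ back to $X$, and we let $\mathcal E$ be the kernel of the map from $V$ to the restriction of $L_1$ to the polar fibres. This is an equivariant extension of $L_1(-2)$ by $L_0$. Its weights over a polar fibre are $0$ and $\pm1$, and $c_1^2-4c_2=-4$.

A line bundle which maps non-trivially to $\mathcal E\subset V$ has non-positive degree on both factors, while $\deg\mathcal E=\vol(S^2)-2\eps^2\vol(\Sigma)>0$. So $\mathcal E$ is stable. By Donaldson \cite{Don} it has a Hermitian-Einstein metric, which is unique up to scale and hence invariant. We take the associated $\mathbf{SO}(3)$-bundle.
\end{proof}

On $Q$ we have $\YM^\eps=E_1+2\|F^+\|^2_{L^2(X)}$. Evaluating an invariant connection on the generator of the action we get a section $\Phi$ with $d_\Xi\Phi=-\iota_{\partial_\theta}F$. Over the polar fibres $\Phi$ does not depend on $\Xi$ and has constant non-zero length. Away from them we can write $\Xi=A(t)+\Phi(t)d\theta$, and then $v_\theta=-d_A\Phi$.

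We use the Yang-Mills flow $\partial_s\Xi=-d_\Xi^*F$, which exists smoothly for all times by Waldron \cite{Wal}. Two smooth solutions satisfy $\frac d{ds}\|\Xi-\tilde\Xi\|_{L^2}^2\le c\sup|F+\tilde F|\,\|\Xi-\tilde\Xi\|^2_{L^2}$. So the flow is unique and preserves invariance. By the same inequality and the bounds below it depends continuously on the initial connection.

\begin{lemma}\label{lem:compact}
There are $\delta_0,c_1>0$ such that the following holds for small $\eps$. Let $\mathcal S^\eps$ be the set of invariant connections with $\YM^\eps\le E_1+\delta_0$.
\begin{enumerate}
\item Every Yang-Mills connection in $\mathcal S^\eps$ satisfies $|F|\le c_1$.
\item For fixed $\eps$, $k$ and $s_0>0$, $|\nabla^kF|$ is uniformly bounded for $s\ge s_0$ along all flow lines which start in $\mathcal S^\eps$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $r$ be the stretched distance from a pole. The energy over $\{r\le1\}$ controls
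\[\int_0^1\left(r\|F_A\|^2+r^{-1}\|d_A\Phi\|^2+r^{-1}\|\nabla_r\Phi\|^2\right)dr .\]
If this is small, $\|\Phi\|$ stays close to its value at the pole, while $\|F_A\|$ and $\|d_A\Phi\|$ are small for some $r$. This contradicts \eqref{eq:poincare}. So every invariant connection has energy at least some $\eta_1>0$ over each of the two polar discs.

Suppose that rescalings of connections in the sets $\mathcal S^\eps$, at stretched scales tending to zero, converge to a non-flat Yang-Mills connection on $\mathbb R^4$. The limit has $\|F^+\|^2_{L^2}\le\delta_0/2$. For small $\delta_0$ it is anti-self-dual by the isolation theorem of Min-Oo \cite{MinOo}, so its energy is at least $E_1$. It misses one of the polar discs, and therefore $E_1+\eta_1\le E_1+\delta_0$. If we choose $\delta_0<\eta_1$, there is no such limit. This proves (1).

Suppose that (2) fails. By the small energy estimate for the flow \cite[Proposition 3.1]{Wal} there are flow lines, times $s_j\ge s_0/2$ and balls of radius $r_j\to0$ which carry a fixed small energy $\eta_2$ at time $s_j$. By the local energy inequality, for $R\ge r_j$ the concentric ball of radius $2R$ carries energy $\eta_2/2$ during $[s_j-\vartheta R^2,s_j]$, with a fixed $\vartheta>0$. The intervals $[s_j-\vartheta R^2,s_j-\vartheta R^2/4]$ with $R=2^ir_j\le\sqrt{r_j}$ do not overlap, their number tends to infinity, and $\int\|d_\Xi^*F\|_{L^2}^2ds$ is bounded. Hence there are $R_j\to0$ and times at which $R_j\|d^*_\Xi F\|_{L^2}\to0$, while a ball of radius $2R_j$ carries energy $\eta_2/2$.

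At these times we rescale around a ball of least radius with energy $\eta_2/2$. After rescaling, $d_\Xi^*F\to0$ in $L^2$. In Coulomb gauges the connections are locally bounded in $W^{2,2}$, so they converge strongly in $W^{1,2}_{\mathrm{loc}}$ to a non-flat Yang-Mills connection on $\mathbb R^4$ (cf. \cite{Schl}). This was excluded above.
\end{proof}

\begin{lemma}\label{lem:gap}
There is a $\delta_1>0$ such that every invariant Yang-Mills connection on $\mathbb C\times\Sigma$ with energy at most $E_1+\delta_0$, $|F|\le c_1$ and $\|F^+\|^2_{L^2}\le\delta_1$ is anti-self-dual.
\end{lemma}

\begin{proof}
Let $r=|z|=e^t$. By invariance a disc of radius $\vartheta r$ centred at $z$ has energy at most $c\vartheta$. So there is an $r_1$ such that theorem \ref{thm:epsreg} gives $|F'|+|\nabla F'|\le cr^{-2}$ for $r\ge r_1$. By \eqref{eq:ym}, $\|d_A^*d_A\Phi\|\le c/r$, and by \eqref{eq:poincare}, $\|\Phi\|_{L^\infty}+\|v_\theta\|\le c/r$. Since the energy is finite, the function $H$ of \eqref{eq:pohozaev} tends to zero along a sequence $t\to\infty$. Therefore $|H|\le cr^{-2}$ and $\|v_t\|\le c/r$. Together with \eqref{eq:local} and $|F|\le c_1$ this gives
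\[|F|\le c(1+r)^{-2},\qquad|\Phi|\le c(1+r)^{-1}.\]

The equation $d_\Xi F^+=0$ is elliptic, so over every $z$
\begin{equation}\label{eq:plus}
|F^+|\le c\|F^+\|_{L^2(D_1(z)\times\Sigma)} .
\end{equation}
Hence $\mathcal N:=\sup(1+r)^{3/2}|F^+|\le c\delta_1^{1/8}$. We write
\[F^+=\sigma\,(r^2dt\wedge d\theta+d\vol_\Sigma)+dt\wedge\beta-d\theta\wedge*\beta .\]
Since the K\"ahler form is parallel, the Weitzenb\"ock formula for $F^+$ gives $|\nabla^*\nabla\sigma|\le c|F^+|^2$. Where $\|\sigma\|>0$ we obtain from \eqref{eq:poincare}
\[\hat\Delta\|\sigma\|\ge c^{-1}\mathbf 1_{\{r\ge r_1\}}\|\sigma\|-c\mathcal N^2(1+r)^{-3}.\]
The function $Y=(L^2+r^2)^{-3/2}$ has $\hat\Delta Y=(9r^2-6L^2)(L^2+r^2)^{-7/2}$. So for a large fixed $L$ a multiple of $\mathcal N^2Y$ is a strict supersolution. By the maximum principle and interior estimates $|\sigma|+|\nabla\sigma|\le c\mathcal N^2(1+r)^{-3}$.

The $dt\wedge d\theta$ component of $d_\Xi F^+=0$ reads
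\[\nabla_t{*\beta}+[\Phi,\beta]=r^2d_A\sigma ,\]
and $\|\beta\|\to0$ as $t\to\infty$. Fix $0<\rho<1$. The Gronwall inequality, applied backwards from infinity, gives $\|\beta\|\le c_\rho\mathcal N^2/r$ and hence $\|F^+\|\le c_\rho\mathcal N^2(1+r)^{-2}$ for $r\ge\rho$. The $L^2$-norm of $F^+$ over $\{r\le\rho\}$ is at most $c\rho\mathcal N$. Now \eqref{eq:plus} yields $\mathcal N\le c\rho\mathcal N+c_\rho\mathcal N^2$. We choose first $\rho$ and then $\delta_1$ small, and we conclude that $\mathcal N=0$.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:failure}]
A \emph{family} consists of a compact manifold $K$, an equivariant bundle $\mathbf Q\to K\times X$ whose restrictions to the sets $\{k\}\times X$ are isomorphic to $Q$, and invariant connections $\Xi_k$ on these restrictions which depend continuously on $k$. It is \emph{$N$-essential} if $K$ cannot be covered by $N$ open sets $U$ over which $\mathbf Q$ is equivariantly isomorphic to $U\times Q$. Let $w_N(\eps)$ be the infimum of $\max_k\YM^\eps(\Xi_k)$ over all $N$-essential families. Since $\YM^{\eps'}\le\max(\eps/\eps',\eps'/\eps)^2\YM^\eps$, it is continuous in $\eps$ once it is finite.

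\medskip
\textbf{Step 1.} \emph{For every $N$, $w_N(\eps)\to E_1$ as $\eps\to0$.}

Let $\mathbf U=(\mathcal A_0(P)\times P)/\mathcal G_0(P)$ be the universal bundle over $\M^g(P)\times\Sigma$. The manifold $\M^g(P)$ is simply connected, and there is a loop $\gamma\subset\Sigma$ for which $\psi=p_1(\mathbf U)/[\gamma]\in H^3(\M^g(P);\mathbb Q)$ is not zero (cf. \cite[Section 9]{AB}). By the Hurewicz theorem $\psi$ is non-zero on some map from $S^3$. We regard this map as a family of based loops parametrised by $S^2$. Concatenating $N$ copies we obtain a family of based loops parametrised by $K=(S^2)^N$.

Consider the instanton of lemma \ref{lem:bundle}. By invariance its energy can concentrate only at the poles, and a rotation invariant harmonic map of finite energy is constant. By theorem \ref{thm:regular}, $e\to0$ and $\|F_A\|=O(\eps^2)$ locally uniformly away from the poles. We fix a large $T$ and pull the instanton back by a smooth function of $t$ which vanishes for $|t|\le T$ and equals $t$ for $|t|\ge2T$.

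On $[-T,T]$ we then replace the constant path $(A(0),\Phi(0))$ by a closed path. It runs linearly, in unit time, to $(A_0,0)$, where $A_0$ is a smooth flat connection with $\|A(0)-A_0\|_{W^{1,2}}=O(\eps^2)$, and at the end it returns in the same way. By \eqref{eq:poincare} these pieces have energy $o(1)$. In between we insert the pull-back of $\mathbf U$ by the loops above, whose base point we join to $[A_0]$ by a shortest geodesic. On this piece we use the horizontal lifts of the loops and $\Phi=0$. Since $\mathcal G_0(P)$ is connected, this defines a family. Its energy is at most $E_1+c_N/T+o(1)$.

It remains to show that the family is $N$-essential. Let $C\subset X$ be the product of a meridian with $\gamma$. Call a trivialisation over $\partial C$ adapted if it makes $\Phi$ equal to a fixed element of the Lie algebra. We choose one for $Q$ and use it for $\mathbf Q$ over $K\times\partial C$. The slant product of the relative Pontryagin class with $[C,\partial C]$ is a class $\omega\in H^2(K;\mathbb Q)$. By excision $\omega$ is a non-zero multiple of the sum of the $N$ generators, so $\omega^N\neq0$.

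Two adapted trivialisations differ by a map into $\mathbf{SO}(2)$. Such a map annihilates $H^3(\mathbf{SO}(3);\mathbb Q)$, so it does not change the relative class. Hence $\omega$ vanishes on every open set over which $\mathbf Q$ is equivariantly a product. If $N$ such sets covered $K$, we would have $\omega^N=0$.

\medskip
\textbf{Step 2.} \emph{For fixed small $\eps$ and large $N$, $w_N(\eps)\ge E_1+\delta_0$.}

By lemma \ref{lem:compact} the gauge classes reached at times $s\ge1$ from $\mathcal S^\eps$ have a compact closure $\mathcal K$ in the $C^\infty$-topology. The sections $\Phi$ converge together with the connections. So each $\Xi\in\mathcal K$ is invariant under a lift of the action with weight one over the polar fibres.

We claim that $\Xi$ has trivial stabiliser. It has no non-zero parallel section, because otherwise \eqref{eq:poincare} would bound $\|F_A\|$ from below on every fibre and the energy would be at least $c^{-1}\eps^{-2}$. So $\Phi$ is determined by $d_\Xi\Phi$ and is fixed by the stabiliser. The axis of a non trivial element of the stabiliser would be a parallel line bundle spanned by $\Phi$ over a polar fibre. It would be trivial on $X$, which gives a parallel section. This proves the claim.

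By the slice theorem every connection whose class is near $[\Xi]$ is mapped into the Coulomb slice at $\Xi$ by a unique bundle isomorphism, which depends continuously on the connection. If the connection is invariant, uniqueness forces this isomorphism to be equivariant. We cover $\mathcal K$ by $N_0$ such neighbourhoods. Applying the flow for time $1$ we see that no family in $\mathcal S^\eps$ is $N_0$-essential.

\medskip
\textbf{Step 3.} \emph{If $w_N(\eps)<E_1+\delta_0$, it is the energy of an invariant Yang-Mills connection on $Q$.}

Take an $N$-essential family with energy at most $w_N(\eps)+1/j$ and apply the flow. Some member still has energy at least $w_N(\eps)$ at time $2$. At some time in $[1,2]$ it therefore satisfies $\|d_\Xi^*F\|_{L^2}^2\le1/j$. As $j\to\infty$ these connections subconverge in $\mathcal K$. By the slice argument of step 2 the equivariant bundle of the limit is isomorphic to $Q$.

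\medskip
\textbf{End of the proof.} Let $0<\delta<\min(\delta_0,\delta_1)$. Given a small $\eps'$, choose $N$ as in step 2. By step 1 and continuity $w_N(\eps)=E_1+\delta$ for some $\eps<\eps'$. So step 3 gives an adiabatic sequence of invariant connections with energy $E_1+\delta$, that is, with $\|F^+\|^2_{L^2}=\delta/2$.

At every scale much larger than $\eps$ the energy can concentrate only at the poles, and the limit map is rotation invariant, hence constant. At the scale $\eps$ the connections converge smoothly near each pole by lemma \ref{lem:compact}, and the two limits are anti-self-dual by lemma \ref{lem:gap}. Thus there are two bubbles and two necks, and in the limit all of $\|F^+\|_{L^2}^2$ lies on the necks. There $\int(|F^+|^2-|F^-|^2)\to0$, because the contributions of $e_0$, $e_2$ and $v_\theta$ tend to zero by theorem \ref{thm:neck}. Hence the necks carry the energy $\delta$ and the bubbles carry $E_1$.
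\end{proof}

\appendix

\section{Estimates on the base}

For a bounded function $f\ge0$ on $B$ and $L\ge1$, let $Y^L(f)$ be the set of points $x$ such that $\int_{D_r(x)}f>Lr$ for some $r>0$. By the Vitali lemma it is covered by finitely many discs whose radii have sum at most $5L^{-1}\int_Bf$.

\begin{lemma}\label{lem:forms}
Let the $1$-forms $\alpha_\nu$ converge weakly to $\alpha$ in $L^2(B)$. Assume that each function $f_\nu=|d\alpha_\nu|+|d^*\alpha_\nu|$ is bounded and that $\sup_\nu\int f_\nu<\infty$. Then $\int_{B\setminus Z_\nu}|\alpha_\nu-\alpha|^2\to0$ for some negligible sets $Z_\nu$.
\end{lemma}

\begin{proof}
By Hodge theory $\alpha_\nu\to\alpha$ in $L^1$, and
\[|\alpha_\nu(x)|\le C+C\int_0^1r^{-2}\int_{D_r(x)}f_\nu\,dr .\]
Let $f_\nu^*$ be the maximal function of $f_\nu$. We split the integral at $r=1/(2+f^*_\nu(x))$ and obtain $|\alpha_\nu|\le CL\log(2+f_\nu^*)$ outside $Y^L(f_\nu)$. The functions $f^*_\nu$ are bounded in weak $L^1$, so the right hand side is bounded in $L^3$. Hence $|\alpha_\nu-\alpha|^2$ is equi-integrable outside $Y^L(f_\nu)$, and its integral there tends to zero. Finally we let $L$ tend to infinity slowly with $\nu$.
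\end{proof}

\begin{lemma}\label{lem:growth}
Let $\Theta_\nu$ be smooth symmetric tensors with $\dv\Theta_\nu=0$, bounded in $L^1(B)$, and let $Z_\nu$ be negligible. Then there are negligible sets $Z'_\nu\supset Z_\nu$ such that $\int_{B\setminus Z_\nu'}\langle\Theta_\nu,\nabla\xi\rangle\to0$ for every smooth vector field $\xi$.
\end{lemma}

\begin{proof}
We use the ball growth of Jerrard and Sandier \cite{Jer,San}. Let $s$ be the sum of the radii in $Z_\nu$. We let all radii grow like $e^t$, and whenever two discs meet we replace them by a disc which contains both and whose radius is the sum of theirs. At time $t$ we have disjoint discs $D_a$ with radii $r_a$ and $\sum r_a=se^t$. The integral of $|\Theta|$ over their union grows at least at the rate $\sum r_a\int_{\partial D_a}|\Theta|$. So at some time $t\le\frac12|\log s|$ this sum is at most $c/|\log s|$. Let $Z'_\nu$ be the union of the discs at that time.

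Let $\xi_a$ be the radial parallel transport of the value of $\xi$ at the centre of $D_a$. Then $|\xi-\xi_a|+|\nabla\xi_a|\le cr_a$ on $D_a$. Since $\dv\Theta=0$,
\[\int_{B\setminus Z'_\nu}\langle\Theta,\nabla\xi\rangle=-\sum_a\int_{\partial D_a}\Theta(\xi-\xi_a,\mathbf n)-\sum_a\int_{D_a}\langle\Theta,\nabla\xi_a\rangle\to0.\qedhere\]
\end{proof}

\end{document}
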